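\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage[vmargin=1in, hmargin=1.25in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\Z{\ensuremath{\mathbb{Z}}}
\newcommand\hP{\ensuremath{\widehat{P}}}
\newcommand\hB{\ensuremath{\widehat{B}}}
\newcommand\ncl[1]{\ensuremath{\langle\!\langle #1 \rangle\!\rangle}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
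\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}

\title{Measure equivalence of hyperbolic groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
The isomorphism problem for hyperbolic groups is solvable, by work of Sela,
Dahmani--Groves, and Dahmani--Guirardel.  We prove that the measure equivalence and
orbit equivalence problems are not, even for torsion-free hyperbolic groups.  The same
construction gives two hyperbolic groups with isomorphic Cayley graphs, one of which is
large while the other has property $(\tau)$.  Thus largeness, property $(\tau)$, and the
vanishing of the virtual first Betti number are not quasi-isometry invariants of
hyperbolic groups.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{section:introduction}

This paper proves two theorems about pairs of word-hyperbolic groups.  The first concerns
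algorithms and the second concerns finite quotients.

\begin{maintheorem}[Undecidability]
\label{maintheorem:undecidable}
No algorithm takes as input finite presentations of two torsion-free hyperbolic groups
and decides whether the groups are measure equivalent.  There is not even an algorithm
that halts on exactly those inputs for which they are.  Both statements also hold
for orbit equivalence.
\end{maintheorem}

\begin{maintheorem}[Finite quotients]
\label{maintheorem:tau}
There exist torsion-free hyperbolic groups $\Gamma^+$ and $\Gamma^-$ with isomorphic
Cayley graphs such that $\Gamma^+$ is large, while $\Gamma^-$ has property $(\tau)$ and
all of its finite-index subgroups have finite abelianization.
\end{maintheorem}

Here two groups have {\em isomorphic Cayley graphs} if their Cayley graphs with respect
to some finite generating sets are isomorphic as unlabeled graphs.  Below we recall the
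remaining terminology, discuss earlier work, and state a third theorem from which these
two follow.

\p{Measure equivalence}
Following Gromov, countable groups $\Gamma$ and $\Gamma'$ are {\em measure equivalent} if
they have commuting measure-preserving actions on a nonzero $\sigma$-finite standard
measure space, each with a fundamental domain of finite measure.  They are {\em orbit
equivalent} if they have essentially free measure-preserving actions on a standard
probability space with the same orbits.  We have
\begin{equation}
\label{eqn:implications}
\text{isomorphic Cayley graphs} \ \Longrightarrow\ \text{orbit equivalent}
\ \Longrightarrow\ \text{measure equivalent};
\end{equation}
see Lemma \ref{lemma:oe} for the first implication and \cite{FurmanSurvey} for the second.
The only invariant we will use is Kazhdan's property (T).  Furman
\cite[Corollary 1.4]{Furman} proved that it is preserved by measure equivalence.

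\p{Decision problems}
For arbitrary finitely presented groups, measure equivalence is undecidable for a simple
reason: a group is measure equivalent to the trivial group exactly when it is finite, and
finiteness is undecidable by the Adian--Rabin theorem.  Hyperbolic groups are far better
behaved.  Sela \cite{Sela} and Dahmani--Groves \cite{DahmaniGroves} solved their
isomorphism problem in the torsion-free case, and Dahmani--Guirardel
\cite{DahmaniGuirardel} solved it in general.  Theorem \ref{maintheorem:undecidable} says
that this effective classification has no counterpart in measured group theory.

The standard source of undecidability for hyperbolic groups is the Rips construction
\cite{Rips}, which writes any finitely presented group $Q$ as a quotient of a hyperbolic
group by a finitely generated normal subgroup.  Baumslag--Miller--Short \cite{BMS} used it
to show that one cannot decide whether a finite subset generates a hyperbolic group.
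Ollivier--Wise \cite{OllivierWise} and Belegradek--Osin \cite{BelegradekOsin} showed that
the kernel can be given property (T).

\p{Quasi-isometries and finite quotients}
A group is {\em large} if a finite-index subgroup of it surjects onto a nonabelian free
group.  A finitely generated group has {\em property $(\tau)$} if it has a uniform Kazhdan
constant for its unitary representations with finite image.  Among all finitely presented
groups, neither property is preserved by quasi-isometries: the simple groups of
Burger--Mozes \cite{BurgerMozes} are quasi-isometric to a product of two free groups.
Property (T) is not preserved either \cite[\S 3.6]{BHV}.  These examples come from
products of trees and from central extensions, and are not hyperbolic.

For hyperbolic groups, the classical candidates are the cocompact lattices in $\SU(2,1)$,
which are all quasi-isometric.  Some have positive first Betti number \cite{Kazhdan}, while
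for others every congruence subgroup has finite abelianization \cite{Rogawski}.  The
latter result says nothing about noncongruence subgroups.  Theorem \ref{maintheorem:tau}
controls all finite-index subgroups.

\begin{remark}
Theorem \ref{maintheorem:tau} does not answer the well-known question of whether property
(T) itself is a quasi-isometry invariant of hyperbolic groups.  By
\eqref{eqn:implications} and Furman's theorem, groups with isomorphic Cayley graphs can
never give a counterexample.
\end{remark}

\p{A first attempt}
Apply the Rips construction with Kazhdan kernel to a group $Q$.  The resulting hyperbolic
group has property (T) exactly when $Q$ does, so property (T) is undecidable for hyperbolic
groups.  This does not prove Theorem \ref{maintheorem:undecidable}.  An invariant can only
show that two groups are inequivalent, and we also need a reason for our groups to be
equivalent whenever the invariant fails to separate them.  The following example is the
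model for what we will do.

\begin{example}
\label{example:model}
Let $D = \langle x,y \mid x^3, y^3 \rangle$, and let $s$ be the automorphism of $D$ that
inverts $x$ and $y$.  The groups $D \times \Z/2$ and $D \rtimes \langle s \rangle$ are both
index-$2$ subgroups of $(D \rtimes \langle s \rangle) \times \Z/2$, so they have the same
coarse geometry.  However, killing the factor of order $2$ has very different effects on
them.  The first becomes the large group $D$.  In the second we get $x = x^{-1}$ and
$y = y^{-1}$, so it becomes trivial.
\end{example}

\p{Twisted pairs}
Our third main theorem reproduces this behavior in hyperbolic groups, and lets an arbitrary
finite presentation control whether the collapse takes place.

\begin{maintheorem}[Twisted pairs]
\label{maintheorem:pairs}
Let $T$ be a nonelementary torsion-free hyperbolic group.  There is an algorithm whose
input is a finite presentation of a group $Q$ with a distinguished generator $g$, and whose
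output is a pair of finite presentations of torsion-free hyperbolic groups $\Gamma^+$ and
$\Gamma^-$.  These groups admit a homomorphism $\theta\colon T \rightarrow \Gamma^-$ such
that the following hold.
\begin{compactenum}[(i)]
\item The group $\Gamma^+$ surjects onto $\Z/3 \ast \Z/3$.
\item If $g$ has infinite order in $Q$, then $\Gamma^+$ and $\Gamma^-$ have isomorphic
Cayley graphs.
\item If $Q$ is trivial, then $\theta$ is surjective.
\item If $Q$ has no nontrivial finite quotients, then $\theta(T)$ surjects onto every
finite quotient of $\Gamma^-$.
\end{compactenum}
\end{maintheorem}

\p{The construction}
We first build a single pair of hyperbolic groups $P^+$ and $P^-$ that are extensions of
the two groups in Example \ref{example:model} by a quotient of $T$.  This step follows the
method of Belegradek--Osin \cite{BelegradekOsin}.  Each of $P^{\pm}$ is hyperbolic relative
to a copy of a free group $F$, and the two copies differ by a character
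$\epsilon\colon F \rightarrow \Z/2$.  We then glue $P^{\pm}$ to a Rips group $\Lambda$ for
$Q$ along a homomorphism $F \rightarrow \Lambda$ that need not be injective.

Everything depends on whether $\epsilon$ descends to the image of $F$.  If it does, then
the twist is invisible in the Cayley graph.  We see this by assembling an isomorphism one
coset at a time, as is done for quasi-isometries and measure equivalences of free products
in \cite{PapasogluWhyte, Gaboriau}.  If $Q$ is trivial, then $\epsilon$ does not descend, and
$\Gamma^-$ collapses onto the image of $T$.  For conclusion (iv), we use the fact that the
kernel of the Rips construction is profinitely dense when $Q$ has no nontrivial finite
quotients.  This observation plays a central role in work of Bridson--Grunewald
\cite{BridsonGrunewald}.

\p{Outline}
In \S \ref{section:reductioni} we deduce Theorems \ref{maintheorem:undecidable} and
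\ref{maintheorem:tau} from Theorem \ref{maintheorem:pairs}.  In \S
\ref{section:reductionii} we reduce Theorem \ref{maintheorem:pairs} to three propositions,
which are proved in \S \ref{section:fixedpair}, \S \ref{section:hyperbolic}, and \S
\ref{section:cayley}.

\section{Reduction I: twisted pairs suffice}
\label{section:reductioni}

This section derives the first two main theorems from the third.

\subsection{Two standard facts}

We begin with the first implication in \eqref{eqn:implications}.  It is well known, and we
include the short proof.

\begin{lemma}
\label{lemma:oe}
Finitely generated groups with isomorphic Cayley graphs are orbit equivalent and measure
equivalent.
\end{lemma}
\begin{proof}
Call the groups $\Gamma$ and $\Gamma'$, and let $X$ be their common Cayley graph.  The group
$G = \Aut(X)$ is locally compact and second countable, and the stabilizer $U$ of a vertex
is compact and open.  Since $\Gamma$ and $\Gamma'$ act simply transitively on the vertices,
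\[G = \bigsqcup_{\gamma \in \Gamma} \gamma U = \bigsqcup_{\gamma' \in \Gamma'} U \gamma'.\]
In particular $G$ contains a cocompact lattice, so its Haar measure is bi-invariant.
Normalize it so that $U$ has measure $1$.

Let $Z$ be a standard probability space with an essentially free measure-preserving action
of $\Gamma \times \Gamma'$.  Let $\Gamma \times \Gamma'$ act on $G$ by left and right
translation, and diagonally on $\Omega = G \times Z$.  This action is essentially free, and
$Y = U \times Z$ is a fundamental domain for each of $\Gamma$ and $\Gamma'$.  The groups
are therefore measure equivalent.  The identifications $Y \cong \Omega/\Gamma'$ and
$Y \cong \Omega/\Gamma$ give essentially free measure-preserving actions of $\Gamma$ and
$\Gamma'$ on the probability space $Y$.  For both actions, the orbits are the intersections
of $Y$ with the orbits of $\Gamma \times \Gamma'$ on $\Omega$.
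\end{proof}

We also need the following form of the Adian--Rabin theorem.

\begin{lemma}
\label{lemma:rabin}
There is a computable sequence of finite presentations of groups $Q_n$, each with a
distinguished generator $g$, with the following properties.
\begin{compactitem}
\item For each $n$, either $Q_n$ is trivial or $g$ has infinite order in $Q_n$.
\item The set of $n$ such that $Q_n$ is nontrivial is not recursively enumerable.
\end{compactitem}
\end{lemma}
\begin{proof}
Let $A$ be the free product of an infinite cyclic group $\langle g \rangle$ with a finitely
presented group that has unsolvable word problem.  Enumerate the words $w_1,w_2,\ldots$ in
the generators of $A$.  The Adian--Rabin construction \cite[Lemma 3.6]{Miller} computes
from $w_n$ a finite presentation of a group $Q_n$ whose generators include those of $A$.
The group $Q_n$ is trivial if $w_n = 1$ in $A$, and otherwise $A$ embeds in $Q_n$ via these
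generators.  The set of $n$ with $w_n = 1$ is recursively enumerable but not recursive, so
its complement is not recursively enumerable.
\end{proof}

\subsection{The reduction}

For the next two proofs, let $T$ be a torsion-free cocompact lattice in $\Sp(2,1)$.  This
is a nonelementary hyperbolic group with property (T); see \cite[\S 3.3]{BHV}.  Note also
that $\Z/3 \ast \Z/3$ has a nonabelian free subgroup of finite index.  The group $\Gamma^+$
in Theorem \ref{maintheorem:pairs} is thus always large, and so never has property (T).

\begin{proof}[Proof of Theorem \ref{maintheorem:undecidable}, assuming Theorem \ref{maintheorem:pairs}]
Apply Theorem \ref{maintheorem:pairs} to the presentations from Lemma \ref{lemma:rabin}.
We get a computable sequence of pairs of presentations of torsion-free hyperbolic groups
$\Gamma_n^+$ and $\Gamma_n^-$.  There are two possibilities for each $n$.
\begin{compactitem}
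\item If $Q_n$ is nontrivial, then $g$ has infinite order, so $\Gamma_n^+$ and $\Gamma_n^-$
have isomorphic Cayley graphs.  By Lemma \ref{lemma:oe}, they are orbit equivalent and
measure equivalent.
\item If $Q_n$ is trivial, then $\Gamma_n^-$ is a quotient of $T$ and so has property (T).
Since $\Gamma_n^+$ does not, Furman's theorem shows that the two groups are not measure
equivalent.  They are therefore not orbit equivalent either.
\end{compactitem}
An algorithm that halted exactly on the equivalent pairs, in either sense, would let us
enumerate the $n$ for which $Q_n$ is nontrivial.  This contradicts Lemma \ref{lemma:rabin}.
\end{proof}

\begin{remark}
The proof applies to any relation that holds for groups with isomorphic Cayley graphs and
that preserves property (T).  Examples include being lattices in a common locally compact
group, integrable measure equivalence, and the von Neumann equivalence of
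Ishan--Peterson--Ruth \cite{IPR}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{maintheorem:tau}, assuming Theorem \ref{maintheorem:pairs}]
Let $Q$ be Higman's four-generator group \cite{Higman} and let $g$ be one of its standard
generators.  Then $Q$ has no nontrivial finite quotients and $g$ has infinite order.  Theorem
\ref{maintheorem:pairs} gives torsion-free hyperbolic groups $\Gamma^{\pm}$ with isomorphic
Cayley graphs such that $\Gamma^+$ is large and $\theta(T)$ surjects onto every finite
quotient of $\Gamma^-$.

Let $(S,\kappa)$ be a Kazhdan pair for $T$ with $S$ finite.  Consider a unitary
representation of $\Gamma^-$ with finite image and no nonzero invariant vectors.  The
subgroup $\theta(T)$ has the same image, so it has no nonzero invariant vectors either.
Every unit vector is therefore moved at least $\kappa$ by an element of $\theta(S)$.  This
proves that $\Gamma^-$ has property $(\tau)$.

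Finally, suppose that a finite-index subgroup $\Gamma' < \Gamma^-$ surjects onto $\Z$.  For
$m \geq 1$, the kernel of the resulting map $\Gamma' \rightarrow \Z/m$ contains a
finite-index normal subgroup $M$ of $\Gamma^-$.  Since $\Gamma^- = \theta(T) M$, we have
$\Gamma' = (\theta(T) \cap \Gamma') M$.  The finite-index subgroup $\theta^{-1}(\Gamma')$ of
$T$ thus surjects onto $\Z/m$ for all $m$, which is impossible for a group with property (T).
\end{proof}

\section{Reduction II: gluing to a fixed pair of groups}
\label{section:reductionii}

We now describe the groups $\Gamma^{\pm}$ and reduce Theorem \ref{maintheorem:pairs} to three
propositions about them.

\subsection{The fixed pair}
\label{section:setup}

The following notation will be in force for the rest of the paper.
\begin{compactitem}
\item Let $F$ be the free group on $t_1,t_2,t_3$, and let $\epsilon\colon F \rightarrow \Z/2$
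be the exponent sum of $t_3$ modulo $2$.
\item Let $\langle \sigma \rangle$ and $\langle z \rangle$ be groups of order $2$.
\item Let $D = \langle x,y \mid x^3,y^3 \rangle$ and $s \in \Aut(D)$ be as in Example
\ref{example:model}, and set $\Delta = (D \rtimes \langle s \rangle) \times \langle z \rangle$.
\end{compactitem}
Our first proposition provides the part of the construction that does not depend on $Q$.

\begin{proposition}
\label{proposition:fixedpair}
Let $T$ be a nonelementary torsion-free hyperbolic group.  There is a finitely generated
group $\hP$ containing $F \times \langle \sigma \rangle$ and a surjection
$\phi\colon \hP \rightarrow \Delta$ with the following properties.
\begin{compactenum}[(i)]
\item The group $\hP$ is hyperbolic relative to $F \times \langle \sigma \rangle$.
\item Every nontrivial finite-order element of $\hP$ is conjugate to $\sigma$.
\item We have $\phi(t_1) = \phi(t_2) = 1$ and $\phi(t_3) = z$ and $\phi(\sigma) = s$.
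\item The group $N = \ker(\phi)$ is a quotient of $T$.
\end{compactenum}
\end{proposition}

\p{Two subgroups of index two}
Fix such a $\hP$.  Define $\chi_+,\chi_-\colon \hP \rightarrow \Z/2$ by composing $\phi$ with
the homomorphisms $\Delta \rightarrow \Z/2$ that vanish on $D$ and take $(s,z)$ to $(1,0)$
and to $(1,1)$, respectively.  Set $P^{\pm} = \ker(\chi_{\pm})$.  Both groups contain $N$,
neither contains $\sigma$, and
\begin{equation}
\label{eqn:quotients}
P^+/N \cong D \times \langle z \rangle \quad \text{and} \quad
P^-/N \cong D \rtimes \langle sz \rangle.
\end{equation}
On $F$ we have $\chi_+ = 0$ and $\chi_- = \epsilon$.  The intersection of $P^{\pm}$ with
$F \times \langle \sigma \rangle$ is thus the image of the embedding
$\iota_{\pm}\colon F \rightarrow P^{\pm}$ defined by
\[\iota_+(t) = t \quad \text{and} \quad \iota_-(t) = t \sigma^{\epsilon(t)}.\]

\p{Gluing}
For a group $\Lambda$ and a homomorphism $\rho\colon F \rightarrow \Lambda$, define
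\begin{equation}
\label{eqn:glue}
\Gamma^{\pm}(\rho) = (\Lambda \ast P^{\pm}) \big/
\ncl{\rho(t_i)^{-1} \iota_{\pm}(t_i) \mid 1 \leq i \leq 3},
\end{equation}
where the double brackets denote normal closure.  Our second proposition says that these
groups are hyperbolic as soon as $\rho$ is injective on a large enough ball.  The radius of
that ball does not depend on $\Lambda$, and the image of $\rho$ is not required to be
quasiconvex.

\begin{proposition}
\label{proposition:hyperbolic}
The groups $P^{\pm}$ are finitely presented, and there is an integer $L$ with the following
property.  Let $\Lambda$ be a torsion-free hyperbolic group and let
$\rho\colon F \rightarrow \Lambda$ be a homomorphism whose kernel contains no nontrivial
element of length at most $L$.  Then $\Gamma^+(\rho)$ and $\Gamma^-(\rho)$ are torsion-free
and hyperbolic.
\end{proposition}

The third says that the two groups have the same geometry when $\epsilon$ descends to
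$\rho(F)$.

\begin{proposition}
\label{proposition:cayley}
Let $\Lambda$ and $\rho$ be as in Proposition \ref{proposition:hyperbolic}, and assume that
$\ker(\rho) \subset \ker(\epsilon)$.  Then $\Gamma^+(\rho)$ and $\Gamma^-(\rho)$ have
isomorphic Cayley graphs.
\end{proposition}

\subsection{The reduction}

The group $\Lambda$ will come from the Rips construction, in the following form.

\begin{lemma}[{Rips \cite{Rips}}]
\label{lemma:rips}
There is an algorithm that takes a finite presentation $\langle X \mid R \rangle$ of a group
$Q$ and an integer $L$, and produces a finite presentation of a torsion-free hyperbolic
group $\Lambda$ with generating set $X \sqcup \{a,b\}$ such that the following hold.
\begin{compactitem}
\item The subgroup $\langle a,b \rangle$ is normal, and the identity map on $X$ induces an
isomorphism $\Lambda/\langle a,b \rangle \cong Q$.
\item No nonempty freely reduced word of length at most $L$ is trivial in $\Lambda$.
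\end{compactitem}
\end{lemma}
\begin{proof}
Rips writes down a $C'(1/6)$ presentation with the first property in which no relator is a
proper power.  Such a presentation defines a torsion-free hyperbolic group.  Each relator
contains a word $a b^{m} a b^{m+1} \cdots a b^{m'}$, and these words can be chosen as long
as we like.  Choose them so that all relators have length greater than $2L$.  By
Greendlinger's lemma \cite[\S V.4]{LyndonSchupp}, a nonempty freely reduced word that is
trivial in $\Lambda$ contains more than half of a relator, so its length exceeds $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem:pairs}, assuming Propositions
\ref{proposition:fixedpair}, \ref{proposition:hyperbolic}, and \ref{proposition:cayley}]
We are given a nonelementary torsion-free hyperbolic group $T$.  Let $P^{\pm}$ and
$\iota_{\pm}$ be as in \S \ref{section:setup}, and let $L$ be as in Proposition
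\ref{proposition:hyperbolic}.  Fix finite presentations of $P^{\pm}$ and words representing
the elements $\iota_{\pm}(t_i)$.  Together with $L$, this is a finite amount of data that
depends only on $T$, and we build it into the algorithm.

Now let the input be a finite presentation of $Q$ with a distinguished generator $g$.  Compute
$\Lambda$ using Lemma \ref{lemma:rips}, and define $\rho\colon F \rightarrow \Lambda$ by
\[\rho(t_1) = a, \qquad \rho(t_2) = b, \qquad \rho(t_3) = g.\]
The algorithm outputs the presentations \eqref{eqn:glue} of
$\Gamma^{\pm} = \Gamma^{\pm}(\rho)$.  By Lemma \ref{lemma:rips} and Proposition
\ref{proposition:hyperbolic}, these groups are torsion-free and hyperbolic.  Let $\theta$ be
the composition
\[T \twoheadrightarrow N \hookrightarrow P^- \longrightarrow \Gamma^-.\]
It remains to check the four conclusions of the theorem.

By \eqref{eqn:quotients}, we have surjections
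$P^+ \rightarrow D \times \langle z \rangle \rightarrow D$, and their composition kills
$\iota_+(F)$.  Together with the trivial map on $\Lambda$, it induces a surjection from
$\Gamma^+$ to $D \cong \Z/3 \ast \Z/3$.  This is conclusion (i).

If $t \in F$ has exponent sum $k$ in $t_3$, then the image of $\rho(t)$ in $Q$ is $g^k$.
When $g$ has infinite order in $Q$, every $t \in \ker(\rho)$ therefore has $k = 0$.  In that
case $\ker(\rho) \subset \ker(\epsilon)$, and conclusion (ii) follows from Proposition
\ref{proposition:cayley}.

The last two conclusions both come from the following claim.  In it, we use the same names
for subgroups of $\Lambda$ and $P^-$ as for their images in $\Gamma^-$.

\begin{claim}
Let $\psi\colon \Gamma^- \rightarrow E$ be a surjection such that
$\psi(\langle a,b \rangle) = \psi(\Lambda)$.  Then $\psi(N) = E$.
\end{claim}
\begin{proof}[Proof of claim]
In $\Gamma^-$ we have $a = \iota_-(t_1) = t_1$ and $b = \iota_-(t_2) = t_2$, and these
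elements lie in $N$.  Our assumption thus gives $\psi(\Lambda) \subset \psi(N)$.  Since
$\Gamma^-$ is generated by $\Lambda$ and $P^-$, it follows that $\psi(P^-) = E$.  Hence
$\psi(N)$ is normal in $E$, and \eqref{eqn:quotients} gives a surjection
\[\pi\colon D \rtimes \langle sz \rangle \longrightarrow E/\psi(N).\]
The element $\iota_-(t_3) = t_3 \sigma$ of $P^-$ maps to $sz$ under $\phi$.  In $\Gamma^-$ it
equals $g \in \Lambda$, so its image under $\psi$ lies in $\psi(N)$.  We deduce that
$\pi(sz) = 1$.  Conjugation by $sz$ inverts $x$ and $y$, so $\pi(x)^2 = \pi(y)^2 = 1$.  As
$x^3 = y^3 = 1$, we get $\pi(x) = \pi(y) = 1$.  The surjection $\pi$ is therefore trivial,
and $\psi(N) = E$.
\end{proof}

For any surjection $\psi\colon \Gamma^- \rightarrow E$, the group
$\psi(\Lambda)/\psi(\langle a,b \rangle)$ is a quotient of $Q$.  If $Q$ is trivial, then the
claim applies to the identity map of $\Gamma^-$, which gives conclusion (iii).  If $Q$ has no
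nontrivial finite quotients, then the claim applies whenever $E$ is finite, which gives
conclusion (iv).
\end{proof}

\section{Constructing the fixed pair}
\label{section:fixedpair}

This section proves Proposition \ref{proposition:fixedpair} using small cancellation over
relatively hyperbolic groups.

\subsection{Osin's theorem}

Let $G$ be a group that is hyperbolic relative to a subgroup $C$.  A subgroup $S < G$ is
{\em suitable} if it is not virtually cyclic, contains an infinite-order element that is not
conjugate into $C$, and normalizes no nontrivial finite subgroup of $G$.  This is equivalent
to the original definition in \cite{OsinSmall}; see \cite[\S 3]{AMO}.

\begin{theorem}[{Osin, \cite[Theorem 2.4]{OsinSmall}}]
\label{theorem:osin}
Let $G$ be hyperbolic relative to $C$, let $S < G$ be suitable, and let
$u_1,\ldots,u_m \in G$.  Then there exist $w_1,\ldots,w_m \in S$ such that the quotient map
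\[\eta\colon G \longrightarrow \overline{G} = G/\ncl{u_1 w_1,\ldots,u_m w_m}\]
has the following properties.
\begin{compactitem}
\item It is injective on $C$, and $\overline{G}$ is hyperbolic relative to $\eta(C)$.
\item The subgroup $\eta(S)$ is suitable in $\overline{G}$.
\item Every finite-order element of $\overline{G}$ is the image of a finite-order element of $G$.
\end{compactitem}
\end{theorem}

\noindent
The statement in \cite{OsinSmall} records only that $\eta(u_i) \in \eta(S)$.  The relators
$u_i w_i$ are the ones imposed in its proof, and this form of the theorem is also the one
used in \cite{BelegradekOsin}.

\subsection{The proof of Proposition \ref{proposition:fixedpair}}

\begin{proof}[Proof of Proposition \ref{proposition:fixedpair}]
We are given a nonelementary torsion-free hyperbolic group $T$, and we must construct an
extension $\hP$ of $\Delta$ by a quotient of $T$.  Start with the free product
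\[G = T \ast (F \times \langle \sigma \rangle) \ast \langle \tilde{x} \rangle \ast \langle \tilde{y} \rangle,\]
where the last two factors are infinite cyclic.  The factors other than
$F \times \langle \sigma \rangle$ are hyperbolic, so $G$ is hyperbolic relative to
$F \times \langle \sigma \rangle$.  The nontrivial finite subgroups of $G$ are the conjugates
of $\langle \sigma \rangle$, and their normalizers are the conjugates of
$F \times \langle \sigma \rangle$.  No nontrivial element of $T$ lies in one of these, so $T$
is suitable.

Define a surjection $\phi_0\colon G \rightarrow \Delta$ that is trivial on $T$, $t_1$, and
$t_2$, and that satisfies
\[\phi_0(t_3) = z, \qquad \phi_0(\sigma) = s, \qquad \phi_0(\tilde{x}) = x, \qquad \phi_0(\tilde{y}) = y.\]
Since $G$ is finitely generated and $\Delta$ is finitely presented, $\ker(\phi_0)$ is the
normal closure of a finite set $U_1$.  Choose finite symmetric generating sets $S_G$ for $G$
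and $S_T$ for $T$, and set
\[U_2 = \{c d c^{-1} \mid c \in S_G,\ d \in S_T\} \subset \ker(\phi_0).\]
Apply Theorem \ref{theorem:osin} to the suitable subgroup $T$ and the elements of
$U_1 \cup U_2$, and let $\eta\colon G \rightarrow \hP$ be the resulting quotient.  Identify
$F \times \langle \sigma \rangle$ with its image.  Conclusions (i) and (ii) of the
proposition are then part of Theorem \ref{theorem:osin}.

Each new relator is the product of an element of $U_1 \cup U_2$ and an element of $T$, and
so lies in $\ker(\phi_0)$.  The map $\phi_0$ thus descends to a surjection
$\phi\colon \hP \rightarrow \Delta$, which satisfies (iii).  Since
$\eta(U_2) \subset \eta(T)$, the subgroup $\eta(T)$ is normal in $\hP$.  It contains
$\eta(U_1)$, whose normal closure is $\ker(\phi)$, and it is contained in $\ker(\phi)$.  We
conclude that $\ker(\phi) = \eta(T)$, which is (iv).
\end{proof}

\begin{remark}
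A recent preprint \cite{OpenAI} constructs a torsion-free hyperbolic group $G$ that is not
residually finite.  None of our theorems depend on it, but it gives a sharper form of
Theorem \ref{maintheorem:tau}.  The intersection $S$ of the finite-index subgroups of $G$ is
a nontrivial normal subgroup, and hence is suitable with $C = 1$.  Applying Theorem
\ref{theorem:osin} to a generating set of $G$, we get a nonelementary torsion-free
hyperbolic quotient $T$ onto which $S$ surjects.  This $T$ has no nontrivial finite
quotients.  Theorem \ref{maintheorem:pairs}, applied to $T$ and Higman's group, then gives
hyperbolic groups with isomorphic Cayley graphs such that one is large and the other has no
nontrivial finite quotients at all.
\end{remark}

\section{The glued groups are hyperbolic}
\label{section:hyperbolic}

Here we prove Proposition \ref{proposition:hyperbolic} by writing $\Gamma^{\pm}(\rho)$ as a
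Dehn filling followed by an amalgamation.

\subsection{Filling and amalgamating}

We need three results on relatively hyperbolic groups.  The first is the Dehn filling
theorem of Osin \cite[Theorem 1.1]{OsinFilling} and Groves--Manning \cite{GrovesManning}.
Its assertion about torsion follows from \cite[Theorem 4.1]{GrovesManningSplit}, which says
that in a sufficiently long filling each finite subgroup is either conjugate into the
peripheral subgroup or the image of a finite subgroup.

\begin{theorem}
\label{theorem:filling}
Let $P$ be a finitely generated torsion-free group that is hyperbolic relative to a subgroup
$C$.  There is a finite set $W \subset C \setminus \{1\}$ such that the following holds for
every normal subgroup $K$ of $C$ disjoint from $W$.  The natural map
$C/K \rightarrow P/\ncl{K}$ is injective, the group $P/\ncl{K}$ is hyperbolic relative to
$C/K$, and $P/\ncl{K}$ is torsion-free if $C/K$ is.
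\end{theorem}

\begin{theorem}[{Dahmani, \cite[Theorem 0.1(2)]{Dahmani}}]
\label{theorem:combination}
Let $B$ be a finitely generated group that is hyperbolic relative to a subgroup $H$, and let
$\Lambda$ be a finitely generated group containing $H$.  Then $\Lambda \ast_H B$ is
hyperbolic relative to $\Lambda$.
\end{theorem}

\begin{theorem}[{see \cite[Corollary 2.41]{OsinMemoir}}]
\label{theorem:relhyp}
A finitely generated group that is hyperbolic relative to a hyperbolic subgroup is hyperbolic.
\end{theorem}

\subsection{The proof of Proposition \ref{proposition:hyperbolic}}

\begin{proof}[Proof of Proposition \ref{proposition:hyperbolic}]
Recall that $P^{\pm}$ has index $2$ in $\hP$ and does not contain $\sigma$.  By conclusion
(ii) of Proposition \ref{proposition:fixedpair}, it is torsion-free.  A finite-index subgroup
of a relatively hyperbolic group is hyperbolic relative to its intersections with conjugates
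of the peripheral subgroup, with one conjugate for each double coset.  Since
$\hP = P^{\pm} \langle \sigma \rangle$, there is just one double coset here.  The group
$P^{\pm}$ is thus hyperbolic relative to $\iota_{\pm}(F)$.  By Theorem \ref{theorem:relhyp}
it is hyperbolic, and in particular finitely presented.

Let $W^{\pm} \subset \iota_{\pm}(F)$ be the finite sets given by Theorem
\ref{theorem:filling}.  Choose $L \geq 1$ to be at least the length of every element of
$\iota_+^{-1}(W^+) \cup \iota_-^{-1}(W^-)$.

Now let $\Lambda$ be a torsion-free hyperbolic group and let $\rho\colon F \rightarrow \Lambda$
be a homomorphism whose kernel $K$ contains no nontrivial element of length at most $L$.  Set
\[H = \rho(F) \cong F/K \quad \text{and} \quad B^{\pm} = P^{\pm}/\ncl{\iota_{\pm}(K)}.\]
The group $H$ is torsion-free since it lies in $\Lambda$.  By Theorem \ref{theorem:filling},
the map $\iota_{\pm}$ induces an embedding of $H$ in $B^{\pm}$, and $B^{\pm}$ is torsion-free
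and hyperbolic relative to $H$.  The relations in \eqref{eqn:glue} identify $\iota_{\pm}(t)$
with $\rho(t)$ for all $t \in F$, so they kill $\iota_{\pm}(K)$.  It follows that
\begin{equation}
\label{eqn:amalgam}
\Gamma^{\pm}(\rho) \cong \Lambda \ast_H B^{\pm}.
\end{equation}
An amalgam of torsion-free groups is torsion-free.  By Theorem \ref{theorem:combination}, this
amalgam is hyperbolic relative to $\Lambda$, and so by Theorem \ref{theorem:relhyp} it is
hyperbolic.
\end{proof}

\section{The glued groups have the same Cayley graph}
\label{section:cayley}

It remains to prove Proposition \ref{proposition:cayley}.  We give a general criterion in \S
\ref{section:amalgams} and verify it in \S \ref{section:cayleyproof}.  For a finite symmetric
generating set $S$ of a group $G$ with $1 \notin S$, let $\Cay(G,S)$ be the graph with vertex
set $G$ in which $\gamma$ and $\gamma'$ are adjacent when $\gamma^{-1} \gamma' \in S$.

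\subsection{Cayley graphs of amalgams}
\label{section:amalgams}

\begin{lemma}
\label{lemma:amalgam}
Let $\Lambda$, $B^+$, and $B^-$ be finitely generated groups, each containing a copy of a group
$H$.  Assume that there is a graph isomorphism
$f\colon \Cay(B^+,S^+) \rightarrow \Cay(B^-,S^-)$ such that $f(1) = 1$ and
\[f(\beta h) = f(\beta) h \quad \quad (\beta \in B^+,\ h \in H).\]
Then $\Lambda \ast_H B^+$ and $\Lambda \ast_H B^-$ have isomorphic Cayley graphs.
\end{lemma}
\begin{proof}
Choose sets of representatives $R_{\Lambda}$ for $\Lambda/H$ and $R^+$ for $B^+/H$, both
containing $1$.  Since $f$ is a bijection that commutes with right multiplication by $H$, the
set $R^- = f(R^+)$ is a set of representatives for $B^-/H$, and it contains $1$.

Say that a {\em string} for $\Lambda \ast_H B^{\pm}$ is a possibly empty product
$u = c_1 \cdots c_k$ whose terms lie alternately in $R_{\Lambda} \setminus \{1\}$ and in
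$R^{\pm} \setminus \{1\}$.  By the normal form theorem for amalgams, each element of
$\Lambda \ast_H B^{\pm}$ can be written uniquely as $uh$ with $u$ a string and $h \in H$.  For
a string $u$ for $\Lambda \ast_H B^+$, let $u'$ be the string for $\Lambda \ast_H B^-$ obtained
by applying $f$ to the terms that lie in $R^+$.  We get a bijection
\[\Phi\colon \Lambda \ast_H B^+ \longrightarrow \Lambda \ast_H B^-, \qquad \Phi(uh) = u'h.\]
We compute $\Phi$ on the left cosets of the two factors.
\begin{compactitem}
\item Each left coset of $\Lambda$ equals $u\Lambda$ for a unique string $u$ that does not end
in $R_{\Lambda}$.  Writing $\lambda \in \Lambda$ as $ch$ with $c \in R_{\Lambda}$ and $h \in H$,
we find that $\Phi(u \lambda) = u' c h = u' \lambda$.
\item Each left coset of $B^+$ equals $uB^+$ for a unique string $u$ that does not end in
$R^+$.  Writing $\beta \in B^+$ as $ch$ with $c \in R^+$ and $h \in H$, we find that
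$\Phi(u \beta) = u' f(c) h = u' f(\beta)$.
\end{compactitem}
In particular, $\Phi$ matches the left cosets of $\Lambda$ in the two amalgams, and matches the
left cosets of $B^+$ with those of $B^-$.

Let $S_{\Lambda}$ be a finite symmetric generating set for $\Lambda$ not containing $1$, and
consider $\gamma_1,\gamma_2 \in \Lambda \ast_H B^+$.  The first computation shows that
$\gamma_1^{-1} \gamma_2 \in S_{\Lambda}$ if and only if
$\Phi(\gamma_1)^{-1} \Phi(\gamma_2) \in S_{\Lambda}$.  Since $f$ is a graph isomorphism, the
second shows that $\gamma_1^{-1} \gamma_2 \in S^+$ if and only if
$\Phi(\gamma_1)^{-1} \Phi(\gamma_2) \in S^-$.  Thus $\Phi$ is an isomorphism between the Cayley
graphs for the generating sets $S_{\Lambda} \cup S^+$ and $S_{\Lambda} \cup S^-$.
\end{proof}

\subsection{The proof of Proposition \ref{proposition:cayley}}
\label{section:cayleyproof}

The following argument completes the proof of Theorem \ref{maintheorem:pairs}, and with it the
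proofs of Theorems \ref{maintheorem:undecidable} and \ref{maintheorem:tau}.

\begin{proof}[Proof of Proposition \ref{proposition:cayley}]
As in \S \ref{section:hyperbolic}, write $K = \ker(\rho)$ and $H = \rho(F)$ and
$B^{\pm} = P^{\pm}/\ncl{\iota_{\pm}(K)}$.  We are assuming that $K \subset \ker(\epsilon)$.  By
\eqref{eqn:amalgam}, it is enough to construct a map $f$ as in Lemma \ref{lemma:amalgam}.

Our assumption implies that $\iota_+(K) = \iota_-(K) = K$.  Since
$\hP = P^{\pm} \langle \sigma \rangle$ and $\sigma$ centralizes $K$, the normal closure of $K$
in $\hP$ equals its normal closure in $P^{\pm}$.  Set $\hB = \hP/\ncl{K}$.  The characters
$\chi_{\pm}$ descend to $\hB$, and $B^{\pm}$ is the kernel of $\chi_{\pm}$ on $\hB$.  We continue
to write $\sigma$ for its image in $\hB$, so $\chi_{\pm}(\sigma) = 1$.

Identify $H$ with the image of $F$ in $\hB$.  This subgroup commutes with $\sigma$.  The copy of
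$h \in H$ used to form the amalgam \eqref{eqn:amalgam} is $h$ itself in $B^+$, and is
$h \sigma^{\chi_-(h)}$ in $B^-$.  Define
\[f\colon B^+ \longrightarrow B^-, \qquad f(\beta) = \beta \sigma^{\chi_-(\beta)}.\]
Each left coset of $\langle \sigma \rangle$ in $\hB$ contains exactly one element of $B^+$ and
exactly one element of $B^-$, and $f$ takes the former to the latter.  It is therefore a
bijection, and $f(1) = 1$.  For $\beta \in B^+$ and $h \in H$, we have
\[f(\beta h) = \beta h \sigma^{\chi_-(\beta) + \chi_-(h)} = f(\beta) \cdot h \sigma^{\chi_-(h)},\]
which is the equivariance required in Lemma \ref{lemma:amalgam}.

We must still choose generating sets.  Since $\hB \neq \langle \sigma \rangle$, it has a finite
symmetric generating set $\Sigma_0$ that is disjoint from $\langle \sigma \rangle$.  Set
\[\Sigma = \langle \sigma \rangle \Sigma_0 \langle \sigma \rangle \quad \text{and} \quad S^{\pm} = \Sigma \cap B^{\pm}.\]
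The sets $S^{\pm}$ are finite and symmetric, and do not contain $1$.

\begin{claim}
The set $S^{\pm}$ generates $B^{\pm}$.
\end{claim}
\begin{proof}[Proof of claim]
Write $\beta \in B^{\pm}$ as $\beta = d_1 \cdots d_k$ with $d_i \in \Sigma_0$, and set
$e_i = \chi_{\pm}(d_1 \cdots d_i)$.  Then $e_0 = e_k = 0$, so
\[\beta = (\sigma^{e_0} d_1 \sigma^{e_1}) (\sigma^{e_1} d_2 \sigma^{e_2}) \cdots (\sigma^{e_{k-1}} d_k \sigma^{e_k}).\]
Each factor lies in $\Sigma$ and in the kernel of $\chi_{\pm}$.
\end{proof}

For $\beta_1,\beta_2 \in B^+$, the elements $\beta_1^{-1} \beta_2 \in B^+$ and
$f(\beta_1)^{-1} f(\beta_2) \in B^-$ lie in the same double coset of $\langle \sigma \rangle$.
As $\Sigma$ is a union of such double cosets, the first lies in $S^+$ exactly when the second
lies in $S^-$.  Hence $f$ is an isomorphism from $\Cay(B^+,S^+)$ to $\Cay(B^-,S^-)$, and Lemma
\ref{lemma:amalgam} applies.
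\end{proof}

\begin{footnotesize}
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{AMO}
G. Arzhantseva, A. Minasyan, and D. Osin, The SQ-universality and residual properties of relatively hyperbolic groups, J. Algebra 315 (2007), 165--177.

\bibitem{BMS}
G. Baumslag, C. F. Miller III, and H. Short, Unsolvable problems about small cancellation and word hyperbolic groups, Bull. London Math. Soc. 26 (1994), 97--101.

\bibitem{BHV}
B. Bekka, P. de la Harpe, and A. Valette, {\it Kazhdan's property (T)}, New Mathematical Monographs 11, Cambridge University Press, 2008.

\bibitem{BelegradekOsin}
I. Belegradek and D. Osin, Rips construction and Kazhdan property (T), Groups Geom. Dyn. 2 (2008), 1--12.

\bibitem{BridsonGrunewald}
M. R. Bridson and F. J. Grunewald, Grothendieck's problems concerning profinite completions and representations of groups, Ann. of Math. (2) 160 (2004), 359--373.

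\bibitem{BurgerMozes}
M. Burger and S. Mozes, Lattices in product of trees, Publ. Math. Inst. Hautes \'Etudes Sci. 92 (2000), 151--194.

\bibitem{Dahmani}
F. Dahmani, Combination of convergence groups, Geom. Topol. 7 (2003), 933--963.

\bibitem{DahmaniGroves}
F. Dahmani and D. Groves, The isomorphism problem for toral relatively hyperbolic groups, Publ. Math. Inst. Hautes \'Etudes Sci. 107 (2008), 211--290.

\bibitem{DahmaniGuirardel}
F. Dahmani and V. Guirardel, The isomorphism problem for all hyperbolic groups, Geom. Funct. Anal. 21 (2011), 223--300.

\bibitem{Furman}
A. Furman, Gromov's measure equivalence and rigidity of higher rank lattices, Ann. of Math. (2) 150 (1999), 1059--1081.

\bibitem{FurmanSurvey}
A. Furman, A survey of measured group theory, in {\it Geometry, rigidity, and group actions}, 296--374, Univ. Chicago Press, 2011.

\bibitem{Gaboriau}
D. Gaboriau, Examples of groups that are measure equivalent to the free group, Ergodic Theory Dynam. Systems 25 (2005), 1809--1827.

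\bibitem{GrovesManning}
D. Groves and J. F. Manning, Dehn filling in relatively hyperbolic groups, Israel J. Math. 168 (2008), 317--429.

\bibitem{GrovesManningSplit}
D. Groves and J. F. Manning, Dehn fillings and elementary splittings, Trans. Amer. Math. Soc. 370 (2018), 3017--3051.

\bibitem{Higman}
G. Higman, A finitely generated infinite simple group, J. London Math. Soc. 26 (1951), 61--64.

\bibitem{IPR}
I. Ishan, J. Peterson, and L. Ruth, Von Neumann equivalence and properly proximal groups, Adv. Math. 438 (2024).

\bibitem{Kazhdan}
D. Kazhdan, Some applications of the Weil representation, J. Analyse Math. 32 (1977), 235--248.

\bibitem{LyndonSchupp}
R. C. Lyndon and P. E. Schupp, {\it Combinatorial group theory}, Springer-Verlag, 1977.

\bibitem{Miller}
C. F. Miller III, Decision problems for groups---survey and reflections, in {\it Algorithms and classification in combinatorial group theory}, 1--59, Springer, 1992.

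\bibitem{OllivierWise}
Y. Ollivier and D. T. Wise, Kazhdan groups with infinite outer automorphism group, Trans. Amer. Math. Soc. 359 (2007), 1959--1976.

\bibitem{OpenAI}
OpenAI, A torsion-free hyperbolic group that is not residually finite, preprint, September 2026, {\tt github.com/openai/math}.

\bibitem{OsinMemoir}
D. Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, Mem. Amer. Math. Soc. 179 (2006), no.~843.

\bibitem{OsinFilling}
D. Osin, Peripheral fillings of relatively hyperbolic groups, Invent. Math. 167 (2007), 295--326.

\bibitem{OsinSmall}
D. Osin, Small cancellations over relatively hyperbolic groups and embedding theorems, Ann. of Math. (2) 172 (2010), 1--39.

\bibitem{PapasogluWhyte}
P. Papasoglu and K. Whyte, Quasi-isometries between groups with infinitely many ends, Comment. Math. Helv. 77 (2002), 133--144.

\bibitem{Rips}
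E. Rips, Subgroups of small cancellation groups, Bull. London Math. Soc. 14 (1982), 45--47.

\bibitem{Rogawski}
J. D. Rogawski, {\it Automorphic representations of unitary groups in three variables}, Annals of Mathematics Studies 123, Princeton University Press, 1990.

\bibitem{Sela}
Z. Sela, The isomorphism problem for hyperbolic groups. I, Ann. of Math. (2) 141 (1995), 217--283.

\end{thebibliography}
\end{footnotesize}

\end{document}
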